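\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem*{Definition}{Definition}
\newtheorem*{Remark}{Remark}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{Problem}[theorem]{Problem}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Core}{Core}
\DeclareMathOperator{\Nor}{Nor}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Hom}{Hom}
\newcommand\R{{\mathbf R}}
\newcommand\Z{{\mathbf Z}}
\newcommand\Q{{\mathbf Q}}
\newcommand\fg{\mathfrak g}
\newcommand\fm{\mathfrak m}
\newcommand\fj{\mathfrak j}
\newcommand\fz{\mathfrak z}
\newcommand\fc{\mathfrak c}
\newcommand\ab{{\mathrm{ab}}}
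\newcommand\from{\colon}

\begin{document}

\title{On the quasi-isometric classification\\ of polycyclic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

Gromov's program asks two things about a class of finitely generated groups: which groups are quasi-isometric to a member of the class, and which members are quasi-isometric to each other. For polycyclic groups the first question was answered for Sol by Eskin, Fisher and Whyte \cite{EFW}, and in general in the recent preprint \cite{OAI}. The second question is open. It includes the classification of nilpotent groups, but it has also remained open for groups at the opposite extreme, such as the mapping tori of Anosov automorphisms of nilmanifolds.

In this paper we separate the two difficulties. Every polycyclic group is quasi-isometric to a completely solvable Lie group, and we prove that the quasi-isometry type determines this Lie group modulo the commutator subgroup of its hypercenter. This solves the classification problem whenever the hypercenter is abelian. Under the same hypothesis we solve the classification problem of Farb and Mosher for finitely presented nilpotent-by-cyclic groups.

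\subsection{Completely solvable models}

A connected, simply connected Lie group $G$ is \emph{completely solvable} if the adjoint representation of its Lie algebra $\fg$ is triangular in some real basis. The diagonal entries are the \emph{weights} of $G$. The common kernel of the weights is the nilradical $M$, and the projection $h\from G\to E=G/M$ is the \emph{height}. The \emph{hypercenter} $H$ is the connected subgroup corresponding to the last term of the upper central series of $\fg$.

A polycyclic group $\Gamma$ is virtually a cocompact lattice in a simply connected solvable Lie group \cite[Theorem 4.28]{Rag}. Discarding the rotational part of the adjoint action gives the \emph{real shadow} of that Lie group \cite{CKLNO}. It is unimodular, completely solvable and quasi-isometric to $\Gamma$, and we call it a \emph{model} of $\Gamma$. Cornulier has conjectured that quasi-isometric completely solvable groups are isomorphic \cite[Conjecture 19.113]{Cor}.

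\subsection{Statement of results}

\begin{theorem}[Classification theorem]\label{thm:main}
Let $G,G'$ be unimodular completely solvable Lie groups, with hypercenters $H,H'$. If $G$ and $G'$ are quasi-isometric, then
$$G/[H,H]\;\cong\;G'/[H',H'].$$
If $H$ is abelian, then $G$ and $G'$ are quasi-isometric if and only if they are isomorphic.
\end{theorem}

\begin{corollary}[Polycyclic groups]\label{cor:poly}
Let $\Gamma,\Gamma'$ be polycyclic groups with models $G,G'$, and suppose that $G$ has abelian hypercenter. Then $\Gamma$ and $\Gamma'$ are quasi-isometric if and only if $G\cong G'$.
\end{corollary}

The hypothesis holds if $G$ has trivial center, or an abelian nilradical, or an abelian Cartan subgroup. It puts no restriction on the nilpotency class of $M$, on the dimension of $E$, or on Jordan blocks. It covers the Anosov mapping tori mentioned above, and the groups of invertible upper triangular matrices over a ring of algebraic integers with infinitely many units.

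\begin{Remark}
For abelian nilradicals, earlier results are due to Eskin--Fisher--Whyte \cite{EFW}, Peng \cite{Pen} and Dymarz \cite{Dym}. The closest result for nonabelian nilradicals is due to Dymarz, Fisher and Xie \cite[Theorem 1.8]{DFX}; see also Ferragut \cite{Fer}. They classify the groups $(N_1\times N_2)\rtimes\R$, where $\R$ expands $N_1$ and contracts $N_2$, provided that the action is diagonalizable and each $N_i$ is Carnot or Carnot-by-Carnot. Such groups have trivial center, so in the unimodular case Theorem~\ref{thm:main} removes both provisos.
\end{Remark}

\begin{Remark}
We do not prove Cornulier's conjecture in full. If $G$ is nilpotent then $H=G$, and Theorem~\ref{thm:main} says nothing new.
\end{Remark}

Next let $\Lambda$ be a finitely generated torsion-free nilpotent group, let $\phi$ be an injective endomorphism whose image has index $d_\phi>1$, and let $\Gamma_\phi$ be the ascending HNN extension. Modulo finite normal subgroups, these are the finitely presented nonpolycyclic nilpotent-by-cyclic groups \cite{BS}. On the real Malcev completion $N$ of $\Lambda$ we have the real Jordan decomposition $\phi=\kappa e^{D_\phi}$, where $\kappa$ is an elliptic automorphism and $D_\phi$ is a derivation with real eigenvalues that commutes with $\kappa$. Put $G_\phi=N\rtimes_{D_\phi}\R$.

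\begin{theorem}[Nilpotent-by-cyclic groups]\label{thm:nbc}
Suppose that $G_\phi$ has abelian hypercenter. Then $\Gamma_\phi$ is quasi-isometric to another such group $\Gamma_\psi$ if and only if $G_\phi\cong G_\psi$ and $d_\phi^{\,p}=d_\psi^{\,q}$ for some positive integers $p,q$.
\end{theorem}

\begin{Remark}
For abelian $\Lambda$ this is the classification theorem of Farb and Mosher \cite{FM2}, who asked for the extension to nilpotent $\Lambda$ in \cite[Problem 14]{FM3}. Ahlin \cite{Ahl} found invariants when $N$ is Carnot and $\phi$ has no eigenvalue of modulus one, and conjectured that a refined absolute Jordan form is also an invariant. In that situation the hypercenter is trivial, and our criterion says that $pD_\phi$ and $qD_\psi$ are conjugate by a Lie algebra isomorphism.

This is stronger than equality of Jordan data, and the sufficient condition in \cite[Theorem 2]{Ahl} has to be read in the stronger sense. For example, on a product of three Heisenberg algebras, give the pairs of generators the eigenvalues $(1,5),(2,6),(3,4)$, or else $(1,6),(2,4),(3,5)$. The two derivations have the same eigenvalues on each layer, but no automorphism conjugates one to the other.
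\end{Remark}

Both theorems come from the following one, in which unimodularity is not assumed. Call a quasi-isometry $F\from G\to G'$ \emph{horizontal respecting} if $h'\circ F-T\circ h$ is bounded for some linear isomorphism $T\from E\to E'$.

\begin{theorem}[Horizontal respecting quasi-isometries]\label{thm:horizontal}
If there is a horizontal respecting quasi-isometry between completely solvable groups $G$ and $G'$, then $H$ is quasi-isometric to $H'$, and $G/[H,H]\cong G'/[H',H']$.
\end{theorem}

To pass from Theorem~\ref{thm:horizontal} to Theorem~\ref{thm:main} we quote the height theorem of the preprint \cite{OAI}, stated below as Theorem~\ref{thm:height}. Theorems~\ref{thm:nbc} and~\ref{thm:horizontal} do not depend on it.

\subsection{Outline of proofs}

Our starting point is the method of \cite{FM2} for the groups $\R^n\rtimes\R$. There a shadowing lemma shows that a horizontal respecting quasi-isometry preserves the center foliation of the vertical flow, and rates of divergence then produce invariant flags of foliations. For $\R^n$ the flags and their rates determine the Jordan form. They do not determine a Lie bracket, so we use flags in a different way.

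\paragraph*{Step 1 (Matched subgroups, \S\ref{sec:dyn1}).}
By shadowing, $F$ preserves the cosets of a Cartan subgroup. We derive rules for finding further subgroups whose cosets are preserved. The rule for normalizers is adapted from Carrasco Piaggio and Sequeira \cite{CS}.

\paragraph*{Step 2 (Flags, \S\ref{sec:dyn2}).}
Some limit of translates of $F$ preserves a complete flag of \emph{normal} subgroups from $H$ to $M$. Following Shalom \cite{Sha}, we put an invariant measure on the space of limits. We find a direction along which the limits are affine, and move it into the center of $M$ by a shearing argument in the manner of Mautner and Ratner \cite{Moo,Rat}.

\paragraph*{Step 3 (Finding the isomorphism, \S\ref{sec:iso}).}
We take a smallest subgroup of $G\times G'$ containing the graph of a flag preserving quasi-isometry. This is a coarse analogue of Zimmer's algebraic hull \cite{Zim}. It is the graph of an isomorphism $G/S\to G'/S'$, and the flag forces $[S',S']\subset[H',H']$. Modulo $[H',H']$ the failure to be a homomorphism therefore takes values in a vector space, where it can be averaged away. Averaging was used to remove shears of Carnot-by-Carnot groups in \cite{DFX}.

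\medskip
Theorems~\ref{thm:main} and~\ref{thm:nbc} are deduced in \S\ref{sec:class}.

\section{Preliminaries}

Lie groups carry left invariant Riemannian metrics. \emph{Bounded} means relatively compact, and $B$ denotes a compact set which may change from one occurrence to the next. An \emph{ideal} of a Lie group is a connected normal subgroup. For $P\subset Q$ we write $\Core_Q(P)=\bigcap_{q\in Q}qPq^{-1}$. The \emph{translates} of a map $f$ between groups are the maps
$$f^g(x)=f(g)^{-1}f(gx).$$
They satisfy $(f^g)^{g_1}=f^{gg_1}$.

In a completely solvable group, $\exp$ is a diffeomorphism. Connected subgroups are closed and completely solvable, and no proper connected subgroup is cocompact. In a simply connected nilpotent group, intersections and normalizers of connected subgroups are connected, so a core is the intersection of finitely many conjugates. If a quasi-isometry carries one closed connected subgroup Hausdorff close to another, it induces a quasi-isometry of their intrinsic metrics, with controlled constants \cite[Lemma 2.1]{FM2}.

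We use the Markov--Kakutani theorem in the following form: a solvable group of continuous affine maps of a nonempty compact convex set has a fixed point. In particular, a solvable group of homeomorphisms of a compact Hausdorff space preserves a Radon probability measure. No topology on the group is needed.

\begin{lemma}[Closed orbits]\label{lem:closed}\quad
\begin{enumerate}
\item[(a)] A connected Lie group of unipotent linear maps has closed orbits.
\item[(b)] Suppose that a connected Lie group $L$ acts linearly, and that the orbit $Lv$ is closed. If $Y\subset L$ and $Y^{-1}v$ is bounded, then $Y\subset\Stab(v)B$.
\item[(c)] If $P_1,\dots,P_n$ are connected subgroups of a simply connected nilpotent group and $B_0$ is compact, then $\bigcap_i P_iB_0\subset(\bigcap_iP_i)B$. In particular, $P_1\subset P_2B_0$ implies $P_1\subset P_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is the Chevalley--Rosenlicht theorem \cite[Theorem 3.1.4]{CG}. Part (b) holds because $L/\Stab(v)\to Lv$ is a homeomorphism. For (c) we may take $n=2$. By Chevalley's theorem, $P_2$ is the stabilizer of a vector $v$ in a unipotent representation. If $p\in P_1$ and $pB_0$ meets $P_2B_0$, then $p^{-1}v$ lies in a fixed bounded set. Now apply (a) and (b) to $P_1$.
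\end{proof}

For a simply connected nilpotent group $J$, let $|j|$ denote the distance from $j$ to $1$ in $J$, and let $\pi\from J\to J^\ab$ be the abelianization.

\begin{theorem}[Pansu \cite{Pan1,Pan2}]\label{thm:pansu}
Let $f\from J\to J'$ be a quasi-isometry of simply connected nilpotent groups. Then $J$ and $J'$ have the same nilpotency class. Moreover there are points $j_k\in J$, numbers $R_k\to\infty$ and a linear isomorphism $A\from J^\ab\to J'^{\,\ab}$ such that, for every $\rho>0$,
$$\sup_{|j|\le\rho R_k}\bigl|\pi'f(j_kj)-\pi'f(j_k)-A\pi(j)\bigr|=o(R_k).$$
\end{theorem}

Indeed, rescalings of $f$ subconverge to a bilipschitz homeomorphism of the asymptotic Carnot groups \cite{Pan1}. At some point this homeomorphism has a derivative which is a graded isomorphism \cite{Pan2}. Take $A$ to be the abelianization of the derivative, and pass to a diagonal sequence.

\section{Dynamics of $G$, Part I: Matched subgroups}\label{sec:dyn1}

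\subsection{The vertical flow}

Since we shall pass to quotients, we allow a \emph{height} on a completely solvable group $G$ to be any surjective homomorphism $h$ to a vector group $E$ through which all the weights factor. Its kernel $M$ is a nilpotent ideal.

Fix $e\in E$ at which no nonzero weight vanishes, and fix $a\in\fg$ lying over $e$. Put $a_t=\exp(ta)$ and $D=\ad a$. For $m\in M$ put
$$\delta_t(m)=a_{-t}ma_t=\exp(e^{-tD}\log m).$$
The generalized kernel $\fc$ of $D$ is a Cartan subalgebra. So the corresponding subgroup $C$ is nilpotent, and $G=CM$. Let $\fm_\lambda$ denote the generalized eigenspaces of $D$ on $\fm$. They are invariant under $C$, and $[\fm_\lambda,\fm_\mu]\subset\fm_{\lambda+\mu}$. Grouping them by sign gives subgroups $M^-$, $M^0=M\cap C$ and $M^+$, and semidirect products $M^{0\pm}=M^\pm\rtimes M^0$. The cosets of $C$ are the center leaves of the \emph{vertical flow} $x\mapsto xa_t$.

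Define $H=\Core_M(M^0)$. An ideal of $\fm$ inside $\fm^0$ commutes with $\fm^\pm$, and the centralizer of $\fm^+\oplus\fm^-$ in $\fm^0$ is an ideal of $\fg$. Therefore
\begin{equation}\label{eq:H}
H=\{c\in M^0: \Ad(c)\text{ is trivial on }\fm^+\oplus\fm^-\}.
\end{equation}
When $M$ is the nilradical, $H$ is the largest ideal on which all weights vanish, which is the hypercenter.

A sequence $m_k\in M$ has \emph{polynomial growth} if $|\log m_k|$ is bounded by a polynomial in $|k|$. One may equivalently use the intrinsic distance in $M$. Evidently
\begin{equation}\label{eq:half}
w\in M^{0\pm}\iff\delta_k(w)\text{ has polynomial growth as }k\to\pm\infty.
\end{equation}

\begin{lemma}[Divergence]\label{lem:diverge}
Let $P$ be a connected subgroup normalized by $C$, with $M^0\subset P\subset M$. If $\delta_k(w)\in Pb_k$ for all $k\in\Z$, where $b_k\in M$ has polynomial growth, then $w\in P$.
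\end{lemma}

\begin{proof}
Let $M_{(i)}$ be the lower central series of $M$. If $w\notin P$, choose $i$ with $w\in PM_{(i)}\setminus PM_{(i+1)}$. The quotient $PM_{(i)}/PM_{(i+1)}$ is a vector group on which $D$ is invertible. In it, $b_k$ has the same image as $\delta_k(w)$. This image grows exponentially in at least one direction, a contradiction.
\end{proof}

Call a sequence $(y_k)_{k\in\Z}$ in $G$ \emph{vertical} if $h(y_k)=h(y_0)+ke$ and the steps $y_k^{-1}y_{k+1}$ are bounded.

\begin{lemma}[Shadowing]\label{lem:shadow}
A vertical sequence can be written $y_k=ya_km_kb_k$, where $m_k\in M^0$ has polynomial growth and $b_k\in M$ is bounded. Both bounds depend only on the bound for the steps. The coset $yC$, called the \emph{shadow}, is the only coset of $C$ from which $(y_k)$ stays at bounded distance. Two vertical sequences have the same shadow if $y_k^{-1}y_k'$ lies in $M$ and has polynomial growth.
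\end{lemma}

\begin{proof}
Suppose first that $y_k=yc_kb_k$ with $c_k\in C$ and $b_k$ bounded. We may arrange that $b_k\in M$ and $c_0=1$. Then $c_k=a_km_k$ with $m_k\in M^0$, and the elements $c_k^{-1}c_{k+1}=a_1\delta_1(m_k)^{-1}m_{k+1}$ are bounded. Since $\delta_1$ is unipotent on $\fm^0$, the sequence $m_k$ has polynomial growth. Let $y_k'=y'a_km_k'b_k'$ be a second such sequence, with $y_k^{-1}y_k'\in M$ of polynomial growth. Then $\delta_k(y^{-1}y')$ has polynomial growth, so $y^{-1}y'\in M^0$ by \eqref{eq:half}.

It remains to find one coset at controlled distance from $(y_k)$. We use induction on $\dim M$; if $M=1$ then $G=C$. Let $Z$ be the center of $M$. Apply the inductive hypothesis to $G/Z$. After a left translation and a bounded change, we may assume that $h(y_0)=0$ and
$$y_k=\exp(z_k)c_k,\qquad c_k\in C,\quad z_k=z_k^++z_k^-\in(\fz\cap\fm^+)\oplus(\fz\cap\fm^-).$$
As $M$ centralizes $Z$, the element $c_k$ acts on $\fz$ by $e^{kD}$. Hence $e^{-kD}(z_{k+1}-z_k)$ is bounded. Summing geometric series, we see that $z=\lim_{k\to-\infty}z_k^++\lim_{k\to+\infty}z_k^-$ exists and that $e^{-kD}(z_k-z)$ is bounded. So $y_k$ stays at controlled distance from $\exp(z)C$.
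\end{proof}

\subsection{Adapted quasi-isometries}

From here to the end of \S\ref{sec:iso}, the groups $G$ and $G'$ have heights with values in the same space $E$. In Theorem~\ref{thm:horizontal} this is arranged by replacing $h'$ with $T^{-1}h'$. We use the same vector $e$ for both groups, and primes refer to $G'$.

\begin{Definition}[Adapted]
A quasi-isometry $f\from G\to G'$ is \emph{adapted} if $f(1)=1$, $h'f=h$, and $f(xC)\subset f(x)C'$ for all $x$.
\end{Definition}

\begin{lemma}\label{lem:adapted}
A quasi-isometry $F$ with $h'F-h$ bounded is at bounded distance from a left translate of an adapted one. An adapted $f$ has an adapted coarse inverse $\bar f$ such that $x^{-1}\bar ff(x)$ and $y^{-1}f\bar f(y)$ are bounded elements of $M^0$ and $M'^0$. The bounds for $\bar f$ depend only on the quasi-isometry constants of $f$.
\end{lemma}

\begin{proof}
After a bounded change, $h'F=h$. The translates $F^g$ then restrict to uniform quasi-isometries $M\to M'$. Let $\Phi(x)$ be the shadow of the vertical sequence $F(xa_k)$. It passes uniformly close to $F(x)$. For $c\in C$ the sequence $F(xa_kc)$ also has shadow $\Phi(x)$. Since $c^{-1}a_{-k}ca_k\in M^0$ has polynomial growth, $F(xca_k)$ has the same shadow. Thus $\Phi(xc)=\Phi(x)$. Move each $F(x)$ a bounded distance into $\Phi(x)$ without changing its height, and then translate on the left so that $1$ goes to $1$.

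The same construction, without the translation, gives a coarse inverse $\bar f$ of an adapted $f$ which preserves heights and cosets. The map $\bar ff$ sends $xC$ into a coset which stays close to the sequence $xa_k$, and this coset must be $xC$. The same holds for $f\bar f$. In particular $\bar f(1)$ is a bounded element of $M^0$, and we may reset it to $1$.
\end{proof}

For adapted $f$, let $\Omega(f)$ be the closure of $\{f^g:g\in G\}$ in the topology of pointwise convergence. It is compact by Tychonoff's theorem. Its members are adapted quasi-isometries with uniform constants, and $G$ acts on it on the right by homeomorphisms. By the first paragraph of the proof of Lemma~\ref{lem:shadow}, for $f_1\in\Omega(f)$ we have
\begin{equation}\label{eq:fa}
f_1(a_k)=a_k'm_k,\quad\text{with $m_k\in M'^0$ of polynomial growth, uniformly in $f_1$.}
\end{equation}

\subsection{Matched subgroups}

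\begin{Definition}[Matching]
Let $P\subset M$ and $P'\subset M'$ be connected subgroups normalized by $C$ and $C'$ respectively. An adapted $f$ \emph{matches} $P$ with $P'$, written $P\sim P'$, if the sets $f^g(P)$, for $g\in G$, are at uniformly bounded Hausdorff distance from $P'$.
\end{Definition}

We record three properties. First, $M^0$ and $M'^0$ normalize $P$ and $P'$, so Lemma~\ref{lem:adapted} shows that $P\sim P'$ if and only if
\begin{equation}\label{eq:sym}
f^g(P)\subset P'B\quad\text{and}\quad\bar f^{\,g'}(P')\subset PB\qquad\text{for all }g\in G,\ g'\in G'.
\end{equation}
When the hypotheses are symmetric in $f$ and $\bar f$, it is thus enough to prove the first inclusion. By Lemma~\ref{lem:closed}(c), matching preserves inclusions in both directions.

Second, a limit $f_1=\lim f^{g_i}$ matches whatever $f$ does. Indeed, the inclusion into $P'B$ passes to the limit. Given $p'\in P'$, points $p_i\in P$ with $f^{g_i}(p_i)$ near $p'$ are bounded, and $f_1$ sends any cluster point of them near $p'$. These bounds are uniform over $\Omega(f)$.

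Third, for \emph{ideals} the condition is unaffected by left translations and bounded changes of $f$. For ideals we therefore use the term for any height preserving quasi-isometry.

\begin{lemma}[Foliations]\label{lem:exact}
Let $f$ be adapted. Then $M\sim M'$, $M^0\sim M'^0$ and $M^{0\pm}\sim M'^{\,0\pm}$. If $P\sim P'$ and $M^0\subset P$, then $f(P)\subset P'$ and $\bar f(P')\subset P$.
\end{lemma}

\begin{proof}
The first two matchings are immediate from \eqref{eq:sym}. For $w\in M$, equation \eqref{eq:fa} gives
$$f^{a_k}(\delta_kw)=f(a_k)^{-1}f(w)f^w(a_k)=m_k^{-1}\,\delta_k'(f(w))\,\tilde m_k,$$
where $m_k,\tilde m_k\in M'^0$ have polynomial growth. With \eqref{eq:half} this shows $f(M^{0\pm})\subset M'^{\,0\pm}$, and the same holds for every adapted map. If $w\in P$, then the left side lies in $P'B$. Since $M'^0\subset P'$, Lemma~\ref{lem:diverge} gives $f(w)\in P'$.
\end{proof}

\begin{lemma}[Operations]\label{lem:ops}
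Suppose $P\sim P'$ and $Q\sim Q'$. Then:
\begin{enumerate}
\item[(a)] $P\cap Q\sim P'\cap Q'$;
\item[(b)] $PQ\sim P'Q'$, if $Q$ and $Q'$ are ideals;
\item[(c)] $\Nor_M(P)\sim\Nor_{M'}(P')$;
\item[(d)] $\Core_Q(P)\sim\Core_{Q'}(P')$, if $M^0\subset P\subset Q$.
\end{enumerate}
In particular $H\sim H'$, and so $H$ and $H'$ are quasi-isometric.
\end{lemma}

\begin{proof}
We check the first inclusion of \eqref{eq:sym} for a translate $f_1=f^g$. Part (a) follows from Lemma~\ref{lem:closed}(c). Part (b) follows from $f_1(pq)=f_1(p)f_1^{\,p}(q)\in P'BQ'B$.

For (c), let $n$ normalize $P$. The coset $nP=Pn$ is at finite Hausdorff distance from $P$, so $f_1(n)P'$ is at finite Hausdorff distance from $P'$. Hence $f_1(n)P'f_1(n)^{-1}\subset P'B$, and $f_1(n)$ normalizes $P'$ by Lemma~\ref{lem:closed}(c).

For (d), write $\Core_{Q'}(P')=\bigcap_i w_iP'w_i^{-1}$ with finitely many $w_i\in Q'$. The points $q_i=\bar f_1(w_i)$ are bounded independently of $g$. They lie in $Q$ by Lemma~\ref{lem:exact}, and $f_1(q_i)\in w_iM'^0$. If $x\in\Core_Q(P)$ then $xq_i\in q_iP$, so $f_1(xq_i)\in w_iP'$, again by Lemma~\ref{lem:exact}. Thus $f_1(x)\in w_iP'w_i^{-1}B$ for each $i$, and Lemma~\ref{lem:closed}(c) applies.
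\end{proof}

\section{Dynamics of $G$, Part II: Flags of ideals}\label{sec:dyn2}

This section proves the following theorem.

\begin{theorem}[Flag theorem]\label{thm:flag}
Let $f_0\from G\to G'$ be adapted. There are chains of ideals
$$H=K_0\subset\dots\subset K_r=M,\qquad H'=K_0'\subset\dots\subset K_r'=M',$$
with successive quotients of dimension at most one, and there is $f\in\Omega(f_0)$ which matches each $K_i$ with $K_i'$.
\end{theorem}

The main point is to find the first line of the flag.

\begin{proposition}[A central line]\label{prop:line}
Let $f_0$ be adapted, and suppose that $M\ne1$ and $H=1$. Then some member of $\Omega(f_0)$ matches a one-dimensional ideal of $G$ with a one-dimensional ideal of $G'$.
\end{proposition}

\subsection{Reduction to Proposition~\ref{prop:line}}

We first find a limit $f$ and matched ideals $H=I_0\subset\dots\subset I_n=M$ for which every step, on both sides, is of one of two kinds: either $\dim I_j/I_{j-1}=1$, or $I_j\subset I_{j-1}M^0$.

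Suppose that $f$ matches ideals $I\sim I'$ with $I\ne M$. If $\Core_M(IM^0)$ is larger than $I$, we take it as the next ideal, using Lemma~\ref{lem:ops}. Otherwise $G/I$ satisfies the hypotheses of Proposition~\ref{prop:line}. The map $f$ induces a height preserving quasi-isometry $G/I\to G'/I'$. Let $\hat f$ be an adapted map obtained from it by Lemma~\ref{lem:adapted}, so that
$$\hat f^{\,gI}(xI)=b(g)^{-1}f^g(x)\,b(gx)I'$$
for a bounded function $b$. Some limit of translates $\hat f^{\,g_iI}$ matches one-dimensional ideals. Pass to a subnet along which $f^{g_i}$ and $b(g_i)$ converge. Then $\lim f^{g_i}$ matches the preimages of these ideals, and it retains all earlier matchings. We replace $f$ by this limit and continue.

It remains to subdivide the steps of the second kind. Let $V_j$ be the image of the Lie algebra of $I_j$ in $\fm/\fm^0$. Then $V_0=0$, $V_n=\fm/\fm^0$ and $\dim V_j/V_{j-1}\le1$. For $i<j$ let $P_{ij}$ be the kernel of the action of $M^0$ on $V_j/V_i$. We claim that
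$$P_{ij}=M^0\cap\Core_{I_jM^0}(I_iM^0).$$
The right side is the kernel of the action of $M^0$ on the manifold $I_jM^0/I_iM^0$, whose tangent space at the base point is $V_j/V_i$. This gives one inclusion. Conversely, modulo $I_i$ an element of $P_{ij}$ commutes with $I_j\cap M^+$ and $I_j\cap M^-$. These two groups generate a group which is transitive on the manifold, so the element acts trivially. By Lemma~\ref{lem:ops} we conclude that $P_{ij}\sim P_{ij}'$.

List the pairs $(i,j)$ in order of increasing $j-i$. Put $Q_0=M^0$, and let $Q_l$ be the intersection of the first $l$ groups $P_{ij}$. The last $Q_l$ is $H$, by \eqref{eq:H}. Let $(i,j)$ be the $l$th pair. If $j-i=1$, then $P_{ij}=M^0$, because $M^0$ acts unipotently. Otherwise $Q_{l-1}\subset P_{i+1,j}\cap P_{i,j-1}$, so $c\mapsto\Ad(c)-1$ defines a homomorphism
$$Q_{l-1}\to\Hom(V_j/V_{j-1},\,V_{i+1}/V_i)$$
with kernel $Q_l$. In both cases $Q_l$ has codimension at most one in $Q_{l-1}$. The same is true in $G'$, and $Q_l\sim Q_l'$.

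For a step of the second kind, the groups $I_{j-1}(I_j\cap Q_l)$ descend from $I_j$ to $I_{j-1}$, losing at most one dimension at a time. They are normalized by $C$, and $M^\pm$ centralizes $I_j/I_{j-1}$, so they are ideals. By Lemma~\ref{lem:ops} they are matched with their counterparts in $G'$. This deduces Theorem~\ref{thm:flag} from Proposition~\ref{prop:line}.\qed

\subsection{Proof of Proposition~\ref{prop:line}}

Write $\Omega=\Omega(f_0)$. Note that $H'=1$, since $H\sim H'$.

\paragraph*{Step 1: An ideal $J$ whose expanding part commutes with $M^0$.}
The center $\fz$ of $\fm$ meets $\fm^0$ trivially, by \eqref{eq:H}. After replacing $e,a,a'$ by their negatives if necessary, $\fz\cap\fm^+\neq0$. Define
$$J=\Core_M\bigl(M^{0+}\cap\Nor_M(M^{0-})\bigr),$$
and define $J'$ in the same way. These are matched ideals, by Lemmas~\ref{lem:exact} and~\ref{lem:ops}. We have $\fj=\fj^0\oplus\fj^+$, and $\fj^+\supset\fz\cap\fm^+$ is nonzero. Since $[\fj,\fm^{0-}]\subset\fj\cap\fm^{0-}=\fj^0$,
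\begin{equation}\label{eq:commute}
[\fj_\lambda,\fm_\mu]=0\qquad\text{if }\lambda>0\ge\mu\text{ and }\mu\ne-\lambda.
\end{equation}
In particular $M^0$ centralizes $J^+$, so $C$ acts on $\fj^+$ through $E$. The same holds in $G'$, as does the following claim.

\begin{claim}\label{claim:central}
If $X\in\fj_\lambda$ with $\lambda>0$, and $[X,\fm^+]=0$, then $X$ is central in $\fm$.
\end{claim}

By \eqref{eq:commute}, $X$ commutes with $\fm_\mu$ for all $\mu\ne-\lambda$. Let $Y\in\fm_{-\lambda}$, and put $U=[X,Y]\in\fj^0$. Then $[U,\fm^-]\subset\fj\cap\fm^-=0$. For $W\in\fm_\mu$ with $\mu>0$ we have $[U,W]=[X,[Y,W]]=0$, because $\mu-\lambda\ne-\lambda$. Since $H=1$, equation \eqref{eq:H} gives $U=0$. This proves the claim.

\paragraph*{Step 2: A cocycle.}
For $f\in\Omega$ and $n\in M^+$, Lemma~\ref{lem:exact} allows us to write
$$f(n)=\beta(f,n)\,\gamma(f,n),\qquad\beta(f,n)\in M'^+,\quad\gamma(f,n)\in M'^0.$$
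For fixed $n$, the function $\beta(\cdot,n)$ is continuous on $\Omega$, and hence bounded. By Lemmas~\ref{lem:adapted} and~\ref{lem:exact}, $\beta(f,\cdot)$ is a bijection $M^+\to M'^+$. It takes $J^+$ onto $J'^+$, because $JM^0\sim J'M'^0$. For $n,n_1\in M^+$ and $c\in C$ the definitions give
\begin{align}
\beta(f,nn_1)&=\beta(f,n)\cdot\gamma(f,n)\,\beta(f^n,n_1)\,\gamma(f,n)^{-1},\label{eq:cocycle}\\
\beta(f^c,c^{-1}nc)&=f(c)^{-1}\beta(f,n)f(c).\label{eq:scale}
\end{align}
When $n_1\in J^+$, the factors $\gamma$ in \eqref{eq:cocycle} cancel.

\begin{claim}\label{claim:cont}
Fix $u\in J^+$. As $m\to1$ in $M$ we have $\beta(f^m,u)\to\beta(f,u)$, uniformly in $f\in\Omega$.
\end{claim}

We first show that $f(m)\in\epsilon M'^0$ for some $\epsilon\in M'$ which tends to $1$ uniformly as $m\to1$. If $m\in M^+$ is small, write $m=\delta_k(n)$ with $k$ large and $n$ bounded. By \eqref{eq:scale} and \eqref{eq:fa}, $\beta(f,m)$ is obtained from a bounded element of $M'^+$ by applying $\delta_k'$ and conjugating by an element of polynomial size. So it is small. The same argument works for $m\in M^-$. A general small $m$ is a product of small elements of $M^-$, $M^+$ and $M^0$, and the assertion follows from $f(xy)=f(x)f^x(y)$.

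Now $f(m)f^m(u)=f(u)f^u(u^{-1}mu)$. Apply the preceding paragraph to $f(m)$ and to $f^u(u^{-1}mu)$. Since $f(u)$ is bounded and $M'^0$ centralizes $J'^+$, we obtain $\beta(f^m,u)M'^0=\epsilon\,\beta(f,u)M'^0$ with $\epsilon\to1$ uniformly. The projection $J'^+\to M'/M'^0$ is an embedding on compact sets, so the claim follows.

\paragraph*{Step 3: A straight vector.}
Choose a $G$-invariant Radon probability measure on $\Omega$, and let $\Omega_0$ be its support. Call $X\in\fj^+$ \emph{straight} if it is a common eigenvector of $C$ and there is a function $\xi\from\Omega_0\to\fj'^+$ such that
$$\beta(f,\exp sX)=\exp\bigl(s\,\xi(f)\bigr)\qquad\text{for all }f\in\Omega_0,\ s\in\R.$$
We call $\xi$ the \emph{slope} of $X$. It is bounded, and it is nowhere zero because $\beta(f,\cdot)$ is injective.

Let $\lambda$ be the least eigenvalue of $D$ on $\fj^+$, and let $X\in\fj_\lambda$ be a common eigenvector of $C$. We show that $X$ is straight. Put $u_s=\exp sX$. By \eqref{eq:scale},
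\begin{equation}\label{eq:selfsim}
\log\beta(f,u_s)=e^{tD'}\log\beta(f^{a_t},u_1),\qquad s=e^{\lambda t}.
\end{equation}
Hence the components of $\log\beta(f,u_s)$ with eigenvalue greater than $\lambda$ are $o(s)$ as $s\to0^+$, uniformly in $f$. If all eigenvalues on $\fj'^+$ exceeded $\lambda$, then $\beta(f,u_1)$ would be a product of $k$ elements of size $o(1/k)$ for every $k$. It would then be trivial, contrary to injectivity. By symmetry, $\lambda$ is also the least eigenvalue on $\fj'^+$.

Let $\eta(f,s)$ be the component of $\log\beta(f,u_s)$ in $\fj_\lambda'$. Projection to this component is a homomorphism on $J'^+$, so
\begin{equation}\label{eq:add}
\eta(f,s+s')=\eta(f,s)+\eta(f^{u_s},s').
\end{equation}
By \eqref{eq:selfsim} we have $\eta(f,s)/s=e^{t(D'-\lambda)}\eta(f^{a_t},1)$. By \eqref{eq:add}, the left side is uniformly bounded for positive integers $s$. Thus for each $f_1\in\Omega$ the polynomial $t\mapsto e^{t(D'-\lambda)}\eta(f_1,1)$ is bounded along a sequence tending to infinity, and so it is constant. It follows that $\eta(f,s)=s\,\eta(f^{a_t},1)$. By invariance of the measure,
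$$\|\eta(\cdot,s)\|_{L^2}=s\,\|\eta(\cdot,1)\|_{L^2}\qquad(s>0).$$
So \eqref{eq:add} is a case of equality in the triangle inequality of a Hilbert space. Therefore $\eta(f,s)/s=\eta(f^{u_s},s')/s'$ almost everywhere, and by continuity everywhere on $\Omega_0$. In other words, $\eta(f,s)=s\,\xi(f)$ for $s>0$, where $\xi(f^{u_s})=\xi(f)$.

Now $\beta(f,u_s)$ is a product of $k$ elements of the form $\exp\bigl(s\xi(f)/k+o(1/k)\bigr)$. Letting $k\to\infty$ gives $\beta(f,u_s)=\exp(s\xi(f))$. Negative values of $s$ follow from \eqref{eq:cocycle}.

\paragraph*{Step 4: Slopes are invariant.}
Let $X$ be any straight vector, with slope $\xi$, and write $\Ad(c)X=e^{\chi(h(c))}X$ for $c\in C$. By \eqref{eq:scale},
$$\xi(f^c)=e^{\chi(h(c))}\Ad(f(c))^{-1}\xi(f).$$
The right side depends only on $h(c)$, and it describes an orbit of a representation of $E$ with real weights. This orbit is bounded, so it is a point. Thus $\xi(f)$ is a common eigenvector of $C'$, and $\xi(f^c)=\xi(f)$. For $n\in M^\pm$ we then have
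$$\xi(f^n)=\xi(f^{na_t})=\xi\bigl((f^{a_t})^{\delta_tn}\bigr).$$
As $t\to\pm\infty$ we have $\delta_tn\to1$. By Claim~\ref{claim:cont}, the difference between the right side and $\xi(f^{a_t})=\xi(f)$ tends to zero. Since $C$ and $M^\pm$ generate $G$, the slope $\xi$ is $G$-invariant.

\paragraph*{Step 5: Moving to the center.}
Suppose that $X$ is straight and $[X,\fm^+]\ne0$. The subspace $[X,\fm^+]\cap\ker\ad X$ of $\fj^+$ is $C$-invariant. It is nonzero because $\ad X$ is nilpotent. Choose in it a common eigenvector $X_1=[X,Y]$, with $Y\in\fm^+$. We show that $X_1$ is straight.

Put $u_t=\exp tX$ and $z_s=\exp sX_1$. These commute, so \eqref{eq:cocycle} and Step~4 give, for $f\in\Omega_0$,
$$\beta(f^{u_t},z_s)=\exp(-t\xi(f))\,\beta(f,z_s)\exp(t\xi(f)).$$
The left side is bounded in $t$ and the right side is polynomial in $t$. So the function $\zeta=\beta(\cdot,z_s)$ on $\Omega_0$ is invariant under every $u_t$. Fix $r\in\R$ and consider
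$$g_t=u_t\exp(rY/t)\,u_{-t}=\exp(rY/t+rX_1),$$
which tends to $z_r$ as $t\to\infty$. By Claim~\ref{claim:cont}, $\zeta(f^{g_t})\to\zeta(f^{z_r})$. On the other hand $\zeta(f^{g_t})=\zeta\bigl((f^{u_t})^{\exp(rY/t)}\bigr)$, and by the same claim this tends to $\zeta(f)$. Hence $\zeta$ is invariant under every $z_r$. By \eqref{eq:cocycle}, $s\mapsto\beta(f,z_s)$ is a homomorphism. It is bounded on bounded intervals, so it is a one-parameter subgroup.

Each passage from $X$ to $X_1$ goes deeper into the lower central series of $\fm$. We therefore arrive at a straight vector $X$ with $[X,\fm^+]=0$. By Claim~\ref{claim:central} it is central in $\fm$.

\paragraph*{Step 6: Conclusion.}
Fix this $X$, put $u_t=\exp tX$, fix $f\in\Omega_0$, and write $\xi=\xi(f)$. We first show that $\xi$ is central in $\fm'$. Given $W\in\fm_\mu'$ with $\mu>0$, choose $n\in M^+$ with $\beta(f,n)=\exp W$. Applying \eqref{eq:cocycle} to both sides of $nu_t=u_tn$ gives
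$$\log\beta(f^{u_t},n)=\Ad\bigl(\gamma(f,u_t)\bigr)^{-1}\bigl(W-t[\xi,W]+\cdots\bigr).$$
The successive terms on the right lie in different generalized eigenspaces of $D'$. The group $M'^0$ preserves these spaces, and it fixes $[\xi,W]\in\fj'^+$. Since the left side is bounded in $t$, we get $[\xi,W]=0$. By Claim~\ref{claim:central}, $\xi$ is central in $\fm'$.

As $X$ and $\xi$ are eigenvectors of $C$ and $C'$, the lines $\R X$ and $\R\xi$ are ideals of $\fg$ and $\fg'$. For a translate $f_1$ of $f$ we have $f_1(u_t)=\exp(t\xi)\gamma$ with $\gamma\in M'^0$. It remains to bound $\gamma$ independently of $f_1$ and $t$. Since $H'=1$, there are finitely many $w_i\in M'$ with $\bigcap_i w_iM'^0w_i^{-1}=1$. Put $q_i=\bar f_1(w_i)$. These points are bounded, and
$$f_1(u_tq_i)=f_1(q_iu_t)\in f_1(q_i)\exp(t\xi)M'^0=\exp(t\xi)\,w_iM'^0.$$
So the bounded element $f_1^{\,u_t}(q_i)$ lies in $\gamma^{-1}w_iM'^0$. This means that $\gamma\in w_iM'^0w_i^{-1}B$ for each $i$. By Lemma~\ref{lem:closed}(c), $\gamma$ is bounded. Thus $f$ matches $\exp\R X$ with $\exp\R\xi$.\qed

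\section{Finding the Isomorphism}\label{sec:iso}

We now prove Theorem~\ref{thm:horizontal}. Fix flags $K_i$, $K_i'$ as in Theorem~\ref{thm:flag}.

\subsection{The hull of a graph}

Consider pairs $(f,L)$ in which $L$ is a connected subgroup of
$$\{(x,y)\in G\times G':h(x)=h'(y)\},$$
and $f\from G\to G'$ is a quasi-isometry which has its graph in $L$ and matches each $K_i$ with $K_i'$. We do not require $f$ to be adapted. Such pairs exist by Theorem~\ref{thm:flag}. Choose one with $\dim L$ minimal.

The projections of $L$ to $G$ and $G'$ have cocompact image, so they are onto. Lifting logarithms linearly gives a continuous section of $L\to G$. Using this section on the pieces of a bounded Borel partition of $G$, we may change $f$ a bounded amount so that it is Borel and its graph remains in $L$. We may also assume $f(1)=1$. The translates of $f$, and their pointwise limits, again have graphs in $L$ and match the flags. We use minimality in the following form.
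\begin{itemize}
\item[($*$)] If a limit of translates of $f$ has its graph in $L_1B$, for a connected subgroup $L_1\subset L$, then $L_1=L$.
\end{itemize}
Indeed, $L_1$ then projects onto $G$, so a bounded change moves the graph into $L_1$.

Let $S=\{x:(x,1)\in L\}$ and $S'=\{y:(1,y)\in L\}$. These are ideals contained in $M$ and $M'$, and $L$ is the preimage of the graph of an isomorphism $G/S\to G'/S'$. Every translate of $f$ covers this isomorphism. Hence $f(S)\subset S'$, and $f$ matches $S$ with $S'$.

\begin{proposition}[Equivariant derivatives]\label{prop:derivative}
Suppose that $f$ matches ideals $J$ and $J'$. Then there is a linear isomorphism $A\from J^\ab\to J'^{\,\ab}$ with
$$\Ad(y)A=A\Ad(x)\qquad\text{for all }(x,y)\in L.$$
When $J=S$, any map $A$ given by Theorem~\ref{thm:pansu} for $f|_S$ has this property.
\end{proposition}

We first draw the consequence for which the flag was built.

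\begin{corollary}\label{cor:abelian}
$[S',S']\subset[H',H']$.
\end{corollary}

\begin{proof}
Put $S_i'=S'\cap K_i'$, which is matched with $S\cap K_i$ by Lemma~\ref{lem:ops}(a). Taking $x=1$ in Proposition~\ref{prop:derivative} shows that $S'$ acts trivially on the abelianization of $S_i'$. Since $S_{i-1}'$ has codimension at most one in $S_i'$, for $i\ge1$ we get
$$[S',S_i']\subset[S_i',S_i']=[S_i',S_{i-1}']\subset[S',S_{i-1}'].$$
Therefore $[S',S']\subset[S',S_0']\subset[S_0',S_0']\subset[H',H']$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:derivative}]
Let $L$ act on $\mathcal W=\Hom(J^\ab,J'^{\,\ab})$ by $(x,y)\cdot A=\Ad(y)A\Ad(x)^{-1}$.

\medskip\noindent\textbf{Step 1: Comparing parallel cosets.}
For a translate $f_1$ of $f$ and $j\in J$, write $f_1(j)=\tilde f_1(j)b$, where $\tilde f_1(j)$ is a nearest point of $J'$. The factors $b$ are bounded, and the maps $\tilde f_1\from J\to J'$ are uniform quasi-isometries. So $|\pi'\tilde f_1(j)|\le c_0(|j|+1)$ for a constant $c_0$.

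Apply Theorem~\ref{thm:pansu} to $\tilde f$. Put $f_k=f^{j_k}$, and write $f(j_k)=\tilde f(j_k)b_k$. Up to a bounded right factor, $\tilde f_k(j)$ equals $b_k^{-1}\tilde f(j_k)^{-1}\tilde f(j_kj)b_k$. Pass to a subsequence with $b_k\to b_\infty$, and replace $A$ by $\Ad(b_\infty)^{-1}A$. When $J=S$ we have $b_k=1$, so $A$ is unchanged. Now
\begin{equation}\label{eq:derivative}
\pi'\tilde f_k(j)=A\pi(j)+o(R_k)\qquad\text{for }|j|=O(R_k).
\end{equation}

Fix $x\in G$ and a unit vector $v\in J^\ab$. Let $j=\exp(R_k\tilde v)$, where $\tilde v$ is a lift of $v$ of bounded length. Evaluating $f_k$ on $xj=(xjx^{-1})x$ gives
$$f_k(x)\,f_k^{\,x}(j)=f_k(xjx^{-1})\,f_k^{\,xjx^{-1}}(x).$$
Both $f_k(x)$ and the last factor are bounded independently of $k$. Hence the elements $f_k(x)\widetilde{f_k^{\,x}}(j)f_k(x)^{-1}$ and $\tilde f_k(xjx^{-1})$ of $J'$ differ by a right factor which is bounded independently of $k$. Apply $\pi'$, divide by $R_k$, and use \eqref{eq:derivative}. This gives
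$$\limsup_k\bigl|\Ad(f_k(x))^{-1}A\Ad(x)v\bigr|\le c_1,$$
where $c_1$ does not depend on $x$ or $v$. Let $f_\infty$ be a cluster point of the $f_k$, and put $\ell(x)=(x,f_\infty(x))\in L$. We have shown that
\begin{equation}\label{eq:bounded}
\{\ell(x)^{-1}\cdot A: x\in G\}\quad\text{is bounded.}
\end{equation}

\medskip\noindent\textbf{Step 2: The orbit $L\cdot A$ is closed.}
The group $L$ is completely solvable, and $h$ is a height on it. The representation $\mathcal W$ is triangular, and its weights factor through $h$. Choose a vector in $E$ at which no nonzero weight of $L$ or of $\mathcal W$ vanishes, and let $\hat a_t,\hat C,\hat M$ be the corresponding objects of \S\ref{sec:dyn1} for $L$. The group $\hat M$ acts unipotently on $\mathcal W$.

Let $x_k$ be the projection of $\hat a_k$ to $G$. The sequence $\ell(x_k)$ is vertical, so Lemma~\ref{lem:shadow} gives $\ell(x_k)=\ell_0\hat a_km_kb_k$. By \eqref{eq:bounded}, the vectors $\hat a_{-k}\ell_0^{-1}\cdot A$ grow at most polynomially in $|k|$. Hence $A_0=\ell_0^{-1}\cdot A$ lies in the generalized weight space of $\hat C$ with weight zero.

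Since $\hat C$ is nilpotent, $\mathcal W$ is the direct sum of its generalized weight spaces. Dividing the action of $c\in\hat C$ on each of them by its eigenvalue gives the unipotent Jordan part $c_u$, and $c\mapsto c_u$ is a homomorphism. The normalizer of the image of $\hat M$ in $\mathrm{GL}(\mathcal W)$ is algebraic, so it contains each $c_u$. Thus this image and the $c_u$ generate a connected unipotent group $U$. We have $c_uA_0=c\cdot A_0$ and $L=\hat M\hat C$. Therefore $L\cdot A=UA_0$, which is closed by Lemma~\ref{lem:closed}(a).

\medskip\noindent\textbf{Step 3: Minimality.}
By \eqref{eq:bounded} and Lemma~\ref{lem:closed}(b), the graph of $f_\infty$ lies in $\Stab(A)B$. The stabilizer is connected: if $\exp Y$ fixes $A$ then so does $\exp tY$, because $Y$ acts with real eigenvalues. By ($*$), $\Stab(A)=L$.
\end{proof}

\subsection{Averaging}

\begin{proposition}\label{prop:average}
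There is a continuous surjective homomorphism $G\to G'/[S',S']$.
\end{proposition}

\begin{proof}
Let $\bar L=L/(1\times[S',S'])$. The kernel of $\bar L\to G$ is the vector group $S'^{\,\ab}$. So the fibers are affine spaces, and multiplication and inversion are affine on fibers. Consider all set-theoretic sections $\tau\from G\to\bar L$ with $\tau(1)=1$, with the topology of pointwise convergence. They form an affine space, on which $G$ acts by the continuous affine maps $\tau\mapsto\tau^g$. The fixed points are exactly the homomorphisms.

Let $\sigma$ be the section given by the graph of $f$, and let $\mathcal K$ be the closed convex hull of its orbit. As $f$ is a quasi-isometry, the members of $\mathcal K$ are uniformly bounded on each compact subset of $G$. In particular $\mathcal K$ is compact. We must choose a fixed point with some care, so that it is onto.

Take $j_k,R_k,A$ from Theorem~\ref{thm:pansu} for $f|_S$, and define a homomorphism $\iota\from S\to\bar L$ by $\iota(s)=(s,A\pi(s))$. By Proposition~\ref{prop:derivative}, conjugation by an element of $\bar L$ lying over $x$ takes $\iota(s)$ to $\iota(xsx^{-1})$. It follows that the compact convex set
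$$\mathcal K_0=\{\tau\in\mathcal K:\tau(sx)=\iota(s)\tau(x)\text{ for all }s\in S,\ x\in G\}$$
is $G$-invariant. We claim that it is nonempty.

Let $w_k$ be the probability density on $S$ proportional to $\max(R_k-|j|,0)$. Haar measure on $S$ is doubling and bi-invariant, so for fixed $s\in S$,
\begin{equation}\label{eq:folner}
\int_S|w_k(js^{-1})-w_k(j)|\,dj=O(1/R_k).
\end{equation}
Put $\tau_k=\int_S\sigma^{j_kj}\,w_k(j)\,dj\in\mathcal K$, and let $\tau$ be a cluster point of the $\tau_k$. By \eqref{eq:folner}, $\tau^s=\tau$ for all $s\in S$. Write $\epsilon_k(j)=\pi'f(j_kj)-\pi'f(j_k)-A\pi(j)$. The second coordinate of $\tau_k(s)$ is
$$A\pi(s)+\int_S\bigl(\epsilon_k(js)-\epsilon_k(j)\bigr)w_k(j)\,dj
=A\pi(s)+\int_S\epsilon_k(j)\bigl(w_k(js^{-1})-w_k(j)\bigr)\,dj.$$
The last integral is $o(R_k)\cdot O(1/R_k)$, which tends to zero. Hence $\tau(s)=\iota(s)$, and $\tau\in\mathcal K_0$.

Since $G$ is solvable, it fixes some $\tau_0\in\mathcal K_0$. This is a homomorphism which is bounded on compact sets. It is continuous, because uniqueness of roots in $\bar L$ gives $\log\tau_0(\exp(Y/n))=\frac1n\log\tau_0(\exp Y)$. Its second coordinate is a homomorphism $G\to G'/[S',S']$. This homomorphism covers the isomorphism $G/S\to G'/S'$ and maps $S$ onto $S'^{\,\ab}$, so it is surjective.
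\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:horizontal}]
The groups $H$ and $H'$ are quasi-isometric by Lemma~\ref{lem:ops}. Proposition~\ref{prop:average} and Corollary~\ref{cor:abelian} give a surjection $G\to G'/[H',H']$. It takes $H$ into the hypercenter of the target, which is the abelian group $H'/[H',H']$. So it factors through $G/[H,H]$. By symmetry the two quotients have the same dimension. As they are simply connected, the surjection $G/[H,H]\to G'/[H',H']$ is an isomorphism.
\end{proof}

\section{The Classification Theorems}\label{sec:class}

\subsection{Polycyclic groups}

The following is part of the ``uniform bounded height'' theorem in \cite[\S1.2]{OAI}.

\begin{theorem}[\cite{OAI}]\label{thm:height}
Let $G$ be a unimodular completely solvable group, and let $h\from G\to E$ be the quotient by its nilradical. For every quasi-isometry $\Phi\from G\to G$ there is $T_\Phi\in\mathrm{GL}(E)$ such that $h\Phi-T_\Phi h$ is bounded.
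\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:poly}]
Let $F\from G\to G'$ be a quasi-isometry, with coarse inverse $\bar F$. Apply Theorem~\ref{thm:height} to the self quasi-isometry $(x,y)\mapsto(\bar F(y),F(x))$ of $G\times G'$, and restrict to the two factors. This gives linear maps $T\from E\to E'$ and $\bar T\from E'\to E$ such that $h'F-Th$ and $h\bar F-\bar Th'$ are bounded. They are mutually inverse, so $F$ is horizontal respecting and Theorem~\ref{thm:horizontal} applies.

If $H$ is abelian then so is $H'$, by Theorem~\ref{thm:pansu}, and hence $G\cong G'$. The corollary follows because a polycyclic group is quasi-isometric to its model.
\end{proof}

\subsection{Nilpotent-by-cyclic groups}

\begin{proof}[Proof of Theorem~\ref{thm:nbc}]
Write $d=d_\phi$ and $d'=d_\psi$. The trace of $D_\phi$ is $\log d>0$, so $N$ is the nilradical of $G_\phi$ and the height is the $\R$ coordinate. The Bass--Serre tree $T_d$ of $\Gamma_\phi$ has a height function, with one downward edge and $d$ upward edges at each vertex. Give $G_\phi$ a left invariant metric which is also invariant under $\kappa$. As in \cite[\S7.1]{FM2}, the group $\Gamma_\phi$ acts properly, cocompactly and isometrically on the fiber product $X_\phi$ of $G_\phi$ and $T_d$ over $\R$.

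Suppose that $G_\phi\cong G_\psi$ and $d^p=d'^{\,q}$. Passing to the finite index subgroups $\Gamma_{\phi^p}$ and $\Gamma_{\psi^q}$, we may assume $d=d'$. An isomorphism $G_\phi\to G_\psi$ preserves the modular function, and hence the height. Together with the identity of $T_d$, it gives a bilipschitz homeomorphism $X_\phi\to X_\psi$.

Conversely, let $F\from X_\phi\to X_\psi$ be a quasi-isometry. The Malcev completions $N,N'$ have the same dimension, by invariance of cohomological dimension \cite{Ger}. So \cite[Theorem 7.7]{FM2} applies. It says that $F$ takes the fiber over each point $v\in T_d$ uniformly Hausdorff close to the fiber over some $v'\in T_{d'}$, and likewise for the preimages of lines. Thus $v\mapsto v'$ is a quasi-isometry of trees, and $F$ induces uniform quasi-isometries $F_v$ between fibers.

We determine the change of height by comparing volumes; compare Whyte \cite{Why}. The fibers of $X_\phi$ are mutually isometric copies of $N$, and the volume of the fiber over $v$ is $d^{-h(v)}$ times a fixed Haar measure $|\cdot|$. Let $A_k\subset N$ be a F{\o}lner sequence of balls, and let $U_k\subset N'$ be the unit neighborhood of $F_v(A_k)$ in the fiber over $v'$. A quasi-isometry changes the volumes of unit neighborhoods by a bounded factor. So for large $k$,
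$$d'^{\,-h(v')}|U_k|\ge c^{-1}d^{-h(v)}|A_k|,$$
where $c$ is independent of $v$. Now let $w\in T_d$. As maps $N\to N'$, the maps $F_v$ and $F_w$ are at finite distance. Hence, in the fiber over $w'$, the set $U_k$ lies uniformly close to the image under $F_w$ of the $R$-neighborhood of $A_k$, where $R$ is independent of $k$. By the F{\o}lner property, for large $k$ and a uniform constant $c$,
$$d'^{\,-h(w')}|U_k|\le c\,d^{-h(w)}|A_k|.$$
Since $v$ and $w$ are arbitrary, the two inequalities show that
\begin{equation}\label{eq:time}
h(v')\log d'-h(v)\log d\quad\text{is bounded.}
\end{equation}

It follows that a line of $T_d$ on which the height is monotone is sent close to a line of the same kind. The preimages of these lines are copies of $G_\phi$ and $G_\psi$. By \eqref{eq:time}, $F$ induces a horizontal respecting quasi-isometry between them. Theorems~\ref{thm:horizontal} and~\ref{thm:pansu} give $G_\phi\cong G_\psi$.

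Finally, the monotone lines of $T_d$ form the space $\Q_d$ of $d$-adic numbers, in which two lines that separate at $v$ are at distance $d^{-h(v)}$. By \eqref{eq:time} the induced bijection $\Q_d\to\Q_{d'}$ is bilipschitz. Cooper's theorem \cite[Appendix, Corollary 10.11]{FM1} says that this happens only if $d$ and $d'$ have a common power.
\end{proof}

\section{Questions}

The flag of Theorem~\ref{thm:flag} stops at $H$, because inside $H$ there is no exponential divergence to use. If it could be continued down to the trivial group, then \S\ref{sec:iso} would give $G\cong G'$ without any change. That section applies to nilpotent groups as well. A positive answer to the following question would therefore complete the classification of polycyclic groups.

\begin{Problem}
If two unimodular completely solvable groups are quasi-isometric, is there a quasi-isometry between them which matches complete flags of ideals in their nilradicals?
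\end{Problem}

Theorem~\ref{thm:height} fails without unimodularity, already for the hyperbolic plane. To apply Theorem~\ref{thm:horizontal}, however, one good quasi-isometry is enough.

\begin{Problem}
If two completely solvable groups are quasi-isometric, is there a horizontal respecting quasi-isometry between them?
\end{Problem}

\end{document}
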